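\documentclass[12pt]{extarticle}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GK}{GKdim}
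\DeclareMathOperator{\Gr}{Gr}

\title{\textbf{Nakai's Conjecture and the Cotangent Correspondence}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
The ring of differential operators on a normal complex surface is generated by functions and derivations if and only if the tangent sheaf is locally free. We prove this, and deduce that the conjectures of Nakai and of Zariski--Lipman are equivalent in dimension two. In any dimension, generation by derivations forces the closure of the cotangent bundle to contract no divisor. Nakai's conjecture follows for log canonical surfaces, for surface singularities of geometric genus at most two, for terminal threefolds, and for local complete intersections of dimension at most three.
\end{abstract}

\section{Introduction}

We study linear differential operators on singular varieties. On a smooth affine variety, each such operator is a polynomial in functions and vector fields. Nakai's conjecture, recorded by Mount and Villamayor \cite{MV}, asserts that this never happens on a singular variety. A second classical test for smoothness is the Zariski--Lipman conjecture \cite{Lip}, which asserts that a variety with locally free tangent sheaf is smooth. Becker \cite{Bec} and Rego \cite{Reg} showed in the 1970s that the first conjecture implies the second.

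Much less is known about the first. It holds for curves \cite{MV}, for varieties with smooth normalization \cite{Tra}, and for rings of invariants of finite groups \cite{Ish}. For cones over curves see \cite{BGG,Vig}. Following Singh \cite{Sin}, a series of papers treated hypersurfaces by constructing operators of order two. This led to the theorem of Li, Xiao and Zuo \cite{LXZ} on isolated hypersurface singularities. To our knowledge, the conjecture was open even for rational surface singularities. The Zariski--Lipman conjecture, by contrast, is known for large classes of surfaces; see \cite{Cor} for a recent account. We show that in dimension two there is no gap between the two problems.

Fix an irreducible affine variety $X=\Spec A$ of dimension $d$ over $\CC$, with function field $K$. Write $D(A)$ for its ring of differential operators, and $D_k(A)$ for the left $A$-module of operators of order at most $k$. Let $\Delta(A)\subseteq D(A)$ be the subalgebra generated by $A$ and $\Der(A)$. We call $X$ a \emph{Nakai variety} if
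\begin{equation}\label{eq:nakai}
D(A)\,=\,\Delta(A).
\end{equation}
This property is local on $X$. The conjecture says that Nakai varieties are smooth. Some authors assume instead that $D_k(A)=D_1(A)^k$ for all $k$. That implies \eqref{eq:nakai}, so our results cover both formulations.

Our use of a Rees algebra follows the work of Kahle, Schenck, Sturmfels and Wiesmann \cite{KSSW} on the likelihood correspondence. They record derivations as linear forms in auxiliary variables, and they ask whether these forms generate the ideal of a Rees algebra. They decide this without computing a saturation, by playing the Cohen--Macaulay property against a count of degrees. For normal $X$, the ring $D(A)$ is the saturation of $\Delta(A)$ along the singular locus, and our comparison is loosely analogous. The relevant correspondence is the following.

\begin{definition}
Let $\theta_1,\ldots,\theta_m$ generate the $A$-module $\Der(A)$. The \emph{cotangent correspondence} $\cW$ is the Zariski closure in $X\times\CC^m$ of
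\[
\bigl\{\,\bigl(x,\xi(\theta_1),\ldots,\xi(\theta_m)\bigr)\;:\;x\in X_{\rm reg},\ \xi\in T^*_xX\,\bigr\}.
\]
The coordinates on $\CC^m$ are $s_1,\ldots,s_m$. The preimage in $\cW$ of a closed set $Z\subseteq X$ is $\cW_Z$.
\end{definition}

The variety $\cW$ is irreducible of dimension $2d$. Its coordinate ring is the Rees algebra of $\Der(A)$. The smallest example already shows the whole mechanism.

\begin{example}[The quadric cone]\label{ex:quadric}
Let $A=\CC[u^2,uv,v^2]$, and let $\fm$ be the ideal of the vertex. The module $\Der(A)$ is generated by the entries of the matrix
\[
\begin{pmatrix} u\,\partial_u & u\,\partial_v\\ v\,\partial_u & v\,\partial_v\end{pmatrix}.
\]
The fiber of $\cW$ over the vertex is the threefold of singular $2\times2$ matrices. The polynomial functions of degree at most two on that threefold form a space of dimension $1+4+9=14$. We shall see that they yield $14$ operators of order at most two that are linearly independent modulo $\fm\Delta(A)$.

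On the other hand, $D_2(A)$ is a Cohen--Macaulay module of rank $6$ over a ring of multiplicity $2$. It needs at most $12$ generators at the vertex. Since $14>12$, some operator of order two lies outside $\Delta(A)$. Here one can guess it, namely $\partial_u^2$. The count has the advantage that it requires no guess.
\end{example}

The article is arranged as follows. Section \ref{sec:main} states the results. In Section \ref{sec:blowup} we pass to a blow-up on which $\Der(A)$ becomes locally free. This gives a lower bound for the size of $\Delta(A)$ in terms of $\cW$. Section \ref{sec:growth} gives the opposing upper bound for $D(A)$ and completes the proofs for surfaces. Section \ref{sec:three} treats threefolds, by lifting the free resolution of a Jacobian matrix.

One word on scope is in order. We do not decide the Zariski--Lipman conjecture for arbitrary surfaces, and nothing below assumes it. Theorem \ref{thm:main} compares the two hypotheses on each individual normal surface. It therefore transfers every positive result, and any two-dimensional counterexample, from either conjecture to the other. In dimension three and higher our results are partial.

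\section{Main Results}\label{sec:main}

We write $T_X$ for the sheaf of derivations on $X$. Our first theorem identifies the normal surfaces that satisfy \eqref{eq:nakai}.

\begin{theorem}\label{thm:main}
For a normal affine surface $X=\Spec A$, the following are equivalent:
\begin{enumerate}
\item[(a)] $D(A)=\Delta(A)$;
\item[(b)] $D_k(A)=D_1(A)^k$ for all $k\geq1$;
\item[(c)] $T_X$ is locally free.
\end{enumerate}
If $T_X$ fails to be free at a point of multiplicity $e$, then some differential operator of order at most $3e-2$ lies outside $\Delta(A)$.
\end{theorem}

The order of the first new operator really does grow linearly with $e$. In particular, operators of order two cannot suffice for surfaces in general.

\begin{example}
Let $X$ be the cone over the rational normal curve of degree $e\geq2$. It is the quotient of $\CC^2$ by the $e$th roots of unity, and it has multiplicity $e$. The ring $D(A)$ consists of the operators in $u,v$ whose homogeneous parts have degree divisible by $e$. An operator of order less than $e$ has no part of negative degree. It is hence a polynomial in $A$ and the four linear vector fields of Example \ref{ex:quadric}. The first operators outside $\Delta(A)$, such as $\partial_u^e$, have order $e$.
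\end{example}

Normality is not needed for the application to Nakai's conjecture.

\begin{theorem}\label{thm:nonnormal}
Let $X$ be a Nakai surface. Then the normalization of $X$ has locally free tangent sheaf. If the normalization is smooth, then so is $X$.
\end{theorem}

A variety with locally free tangent sheaf is normal \cite{Lip}. Theorems \ref{thm:main} and \ref{thm:nonnormal} thus give the converse to the result of Becker and Rego in dimension two.

\begin{corollary}\label{cor:equiv}
Nakai's conjecture for surfaces is equivalent to the Zariski--Lipman conjecture for surfaces.
\end{corollary}

A normal surface germ with free tangent sheaf is known to be smooth under each of the hypotheses in the next statement. See \cite{Dru,GKov} for (1), \cite{BG} for (2), \cite{Hoc} for (3), and \cite{Kal} for (4).

\begin{corollary}\label{cor:classes}
Nakai's conjecture holds for a surface provided each singular point of its normalization is of one of the following kinds:
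\begin{enumerate}
\item[(1)] log canonical;
\item[(2)] of geometric genus at most two, for instance rational or minimally elliptic;
\item[(3)] quasi-homogeneous;
\item[(4)] a complete intersection.
\end{enumerate}
\end{corollary}

We next state the result that holds in every dimension.

\begin{theorem}\label{thm:small}
Let $X$ be a normal Nakai variety. If $Z\subset X$ is closed of codimension at least two, then $\cW_Z$ has codimension at least two in $\cW$. The sheaf $T_X$ is locally free outside a closed set of codimension at least three.
\end{theorem}

For threefolds this leaves finitely many points to examine, and we can exclude two important kinds.

\begin{theorem}\label{thm:three}
Let $x$ be an isolated singular point of a normal threefold $X$. Suppose that the analytic germ $(X,x)$ is the quotient of a complete intersection germ, possibly smooth, by a finite group acting freely off the origin. Then $X$ is not a Nakai variety.
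\end{theorem}

\begin{corollary}\label{cor:three}
Nakai's conjecture holds for threefolds with terminal singularities, and for local complete intersections of dimension at most three.
\end{corollary}

\section{The Blow-up of the Module of Derivations}\label{sec:blowup}

The main difficulty with \eqref{eq:nakai} is cancellation. A sum of long products of derivations can have small order, and its symbol need not be a polynomial in the symbols of derivations. We show in this section that the symbol is nevertheless integral over the Rees algebra. Neither normality nor \eqref{eq:nakai} is assumed here.

We regard $D(A)$ as the subring of $D(K)$ of operators that map $A$ into $A$. The module $D_k(A)$ is finitely generated of rank $\binom{k+d}{d}$. For $x\in X_{\rm reg}$, evaluation on $\theta_1,\ldots,\theta_m$ embeds $T_x^*X$ as a $d$-plane in $\CC^m$. Let
\[
Y\,\subset\,X\times\Gr(d,\CC^m)
\]
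be the closure of the graph of this map. The projection $\pi:Y\to X$ is projective and birational. The $\theta_j$ generate a locally free $\cO_Y$-submodule $\cL$ of $\Der(K)$, of rank $d$. It is dual to the tautological bundle. The total space of the tautological bundle is
\[
\widetilde\cW\,=\,\bigl\{\,(x,\Pi,s)\;:\;(x,\Pi)\in Y,\ s\in\Pi\,\bigr\}.
\]
It is irreducible and proper over $X\times\CC^m$. Hence it maps \emph{onto} $\cW$.

\begin{lemma}\label{lem:fibers}
For every $x\in X$ we have $\dim\cW_x\geq d$, with equality if and only if $\pi^{-1}(x)$ is finite. If $X$ is normal, then equality holds if and only if $T_X$ is free at $x$.
\end{lemma}

\begin{proof}
The fiber $\cW_x$ is the union of the $d$-planes parametrized by $\pi^{-1}(x)$. A variety of dimension $d$ contains only finitely many $d$-planes. This gives the first statement.

If $\pi^{-1}(x)$ is finite, then $\pi$ is finite and birational near $x$. For normal $X$ it is then an isomorphism near $x$, and $T_X=\cL$ there. Conversely, if $T_X$ is free at $x$, then the map to the Grassmannian extends to $x$.
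\end{proof}

The variety $Y$ is covered by affine charts, one for each set of $d$ generators that is a $K$-basis of $\Der(K)$. Renumber so that this set is $\theta_1,\ldots,\theta_d$, and write
\[
\theta_j\,=\,\sum_{i=1}^d b_{ji}\,\theta_i\qquad\text{with }b_{ji}\in K .
\]
The coordinate ring of the chart is $B=A[b_{ji}]$. The corresponding chart of $\widetilde\cW$ has coordinate ring $B[s_1,\ldots,s_d]$, and $s_j=\sum_i b_{ji}s_i$ on it.

The next lemma says that $\cL$ is a Lie algebroid. The same observation underlies the blow-up of a singular foliation, as studied by Mohsen \cite{Moh}. The last assertion is an instance of Rinehart's Poincar\'e--Birkhoff--Witt theorem \cite{Rin}.

\begin{lemma}\label{lem:pbw}
Every derivation of $A$ maps $B$ into $B$. Moreover,
\begin{equation}\label{eq:pbw}
\Delta(A)\;\subseteq\;\bigoplus_{\alpha\in\NN^d}B\cdot\theta_1^{\alpha_1}\cdots\theta_d^{\alpha_d}.
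\end{equation}
\end{lemma}

\begin{proof}
Put $L=B\theta_1\oplus\cdots\oplus B\theta_d$. This contains $\Der(A)$. For $\theta\in\Der(A)$ we have
\[
\sum_{i=1}^d\theta(b_{ji})\,\theta_i\;=\;[\theta,\theta_j]\,-\,\sum_{i=1}^d b_{ji}\,[\theta,\theta_i].
\]
All brackets on the right lie in $\Der(A)$. So the left side lies in $L$, which means that $\theta(b_{ji})\in B$. Thus $L$ acts on $B$, and $L$ is closed under brackets.

Any product of elements of $B$ and $L$ can now be reordered, by induction on the number of factors from $L$, into a left $B$-linear combination of the monomials in \eqref{eq:pbw}. The sum is direct because the monomials with $|\alpha|\leq k$ form a left $K$-basis of $D_k(K)$.
\end{proof}

For $\gamma\in\NN^m$ we abbreviate $\theta^\gamma=\theta_1^{\gamma_1}\cdots\theta_m^{\gamma_m}$, using one fixed ordering of the generators.

\begin{proposition}\label{prop:symbol}
Let $Z\subseteq X$ be closed with ideal $I$. Suppose that the operator
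\[
P\,=\,\sum_{|\gamma|\leq k}a_\gamma\,\theta^\gamma\qquad(a_\gamma\in A)
\]
lies in $I\Delta(A)$. Then the polynomial $\sigma=\sum_{|\gamma|=k}a_\gamma s^\gamma$ vanishes on $\cW_Z$.
\end{proposition}

\begin{proof}
Fix a chart as above. By \eqref{eq:pbw}, all coefficients of $P$ in the basis $\theta_1^{\alpha_1}\cdots\theta_d^{\alpha_d}$ lie in $IB$. Only terms with $|\alpha|\leq k$ occur, since $P$ has order at most $k$. Hence the symbol of $P$ in degree $k$ lies in $IB[s_1,\ldots,s_d]$. That symbol is the pullback of $\sigma$ to the chart. So this pullback vanishes at all points of $\widetilde\cW$ over $Z$. These points map onto $\cW_Z$.
\end{proof}

This justifies the number $14$ in Example \ref{ex:quadric}. For general use we extract the following lower bound.

\begin{corollary}\label{cor:lower}
Let $w=\dim\cW_Z$. There exist $z_1,\ldots,z_r\in A$ and $\delta_1,\ldots,\delta_t\in\Der(A)$, with $r+t=w$, such that the ordered monomials $z^\beta\delta^\gamma$ are linearly independent over $\CC$ modulo $I\Delta(A)$. If $Z$ is a point, then $r=0$.
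\end{corollary}

\begin{proof}
Take a component $C$ of $\cW_Z$ of dimension $w$. Choose a transcendence basis of its function field among the elements of $A$ and the coordinates $s_j$. Let $z_1,\ldots,z_r$ be the chosen elements of $A$, and let $\delta_1,\ldots,\delta_t$ be the $\theta_j$ that belong to the chosen $s_j$.

Suppose that a nontrivial combination of the monomials lies in $I\Delta(A)$. Let $k$ be the largest value of $|\gamma|$ that occurs in it. Proposition \ref{prop:symbol} then gives a nontrivial algebraic relation on $C$ among the members of the transcendence basis. This is absurd.
\end{proof}

\begin{remark}
Lemma \ref{lem:pbw} shows that the symbol of every element of $\Delta(A)$ is a regular function on $\widetilde\cW$. As $\widetilde\cW\to\cW$ is proper, the graded ring of $\Delta(A)$ for the order filtration is a finite module over the Rees algebra of $\Der(A)$. In particular, it is finitely generated for every $X$. This is false for $D(A)$, by \cite{BGG}.
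\end{remark}

\section{Multiplicities and Growth}\label{sec:growth}

We now bound $D(A)$ from above. The only input is that it has depth at least two.

\begin{lemma}\label{lem:depth}
Let $A$ be normal, and let $a,b\in A$ generate an ideal of height two. Then $a,b$ is a regular sequence on the left $A$-modules $D_k(A)$ and $D(A)$.
\end{lemma}

\begin{proof}
These modules are torsion-free. Suppose that $bP=aQ$. Then $b\,P(g)\in aA$ for all $g\in A$. Since $A$ is normal, $b$ is a nonzerodivisor modulo $a$, so $P(g)\in aA$. Thus $a^{-1}P$ maps $A$ into $A$, and it has the same order as $P$.
\end{proof}

Let $X$ be a normal surface, and let $x$ be a point of multiplicity $e$ with maximal ideal $\fm$. By Lemma \ref{lem:depth}, the module $D_k(A)$ is maximal Cohen--Macaulay at $x$. The number of generators of such a module is at most its multiplicity, which is $e$ times its rank. Therefore
\begin{equation}\label{eq:upper}
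\dim_\CC D_k(A)/\fm D_k(A)\;\leq\;e\binom{k+2}{2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication from (c) to (b) is the argument of Becker and Rego. The symbol of $P\in D_k(A)$ is a section of $\Sym^kT_X$ over $X_{\rm reg}$. This sheaf is locally free and $X$ is normal, so the section extends to $X$. It is then the symbol of an element of $D_1(A)^k$. Subtract that element and use induction on $k$. Clearly (b) implies (a).

It remains to prove the last statement, which shows that (a) implies (c). Suppose that $T_X$ is not free at $x$. By Lemma \ref{lem:fibers} we have $\dim\cW_x\geq3$. Corollary \ref{cor:lower} provides three derivations whose ordered monomials are linearly independent modulo $\fm\Delta(A)$. Those of degree at most $k$ lie in $D_k(A)$. If $D_k(A)\subseteq\Delta(A)$, then they are also independent modulo $\fm D_k(A)$. In that case
\begin{equation}\label{eq:lower}
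\dim_\CC D_k(A)/\fm D_k(A)\;\geq\;\binom{k+3}{3}\;=\;\frac{k+3}{3}\binom{k+2}{2}.
\end{equation}
Comparing \eqref{eq:upper} with \eqref{eq:lower} gives $k\leq3e-3$. Hence $D_{3e-2}(A)\not\subseteq\Delta(A)$.
\end{proof}

We turn to varieties that are not normal. Write $\bar A$ for the normalization of $A$, and $\fc$ for the conductor. Every derivation of $A$ maps $\bar A$ into itself, by Seidenberg \cite{Sei1}. We also have $\fc\,D_k(\bar A)\subseteq D_k(A)$, since these operators map $\bar A$ into $\fc$. The next lemma is due to Traves \cite{Tra}. We include its short proof.

\begin{lemma}\label{lem:traves}
A Nakai variety $X$ is smooth at each point over which its normalization is smooth. In particular, $X$ is smooth in codimension one.
\end{lemma}

\begin{proof}
After shrinking $X$, we may assume that $\bar A$ is smooth. Derivations of $A$ preserve $A$ and $\bar A$, so they preserve $\fc$ and $\fc^2$. By \eqref{eq:nakai}, all of $D(A)$ preserves $\fc^2$. Now $\bar A$ is a simple $D(\bar A)$-module \cite[\S15.3]{MR}, so the values of $D(\bar A)$ on $\fc^2$ span $\bar A$. Multiplying by $\fc$ gives $\fc\subseteq\fc^2$. A nonzero idempotent ideal in a Noetherian domain is the unit ideal. So $A=\bar A$.
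\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonnormal}]
The second statement is Lemma \ref{lem:traves}. That lemma also shows that $X$ has finitely many singular points, so $\fc$ has finite colength in $\bar A$. Since $D(A)=\Delta(A)$ preserves $\bar A$, we have
\[
\fc\,D_k(\bar A)\;\subseteq\;D_k(A)\;\subseteq\;D_k(\bar A).
\]
Let $x\in X$ have maximal ideal $\fm$. These inclusions give
\[
\dim_\CC D_k(A)/\fm D_k(A)\;\leq\;\dim_\CC D_k(\bar A)/\fm\fc\,D_k(\bar A).
\]
The ring $\bar A/\fm\fc$ is Artinian, so the right side is $O(k^2)$, by \eqref{eq:upper} for $\bar A$. If $\dim\cW_x\geq3$, then \eqref{eq:lower} holds for all $k$, which is impossible. Hence all fibers of $\pi$ are finite, by Lemma \ref{lem:fibers}.

Thus $\pi$ is finite and birational, and the normalization $\bar X\to X$ factors through $Y$. The pullback of $\cL$ to $\bar X$ is a vector bundle that agrees with $T_{\bar X}$ outside finitely many points. Both sheaves are reflexive, so they are isomorphic.
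\end{proof}

In higher dimension, reflexive modules need not be Cohen--Macaulay, and \eqref{eq:upper} is not available. We replace multiplicity by Gelfand--Kirillov dimension, of which we need two standard facts. First, the ring of differential operators on a smooth affine variety of dimension $d$ has Gelfand--Kirillov dimension $2d$ \cite[\S15.3]{MR}. Second, if $\varphi$ is an injective endomorphism of a finitely generated module $M$ over a finitely generated algebra, then
\begin{equation}\label{eq:drop}
\GK\bigl(M/\varphi M\bigr)\;\leq\;\GK(M)-1;
\end{equation}
see \cite[Proposition 5.1]{KL}. The argument below is a noncommutative form of Burch's inequality \cite{Bur} between analytic spread and depth.

\begin{proof}[Proof of Theorem \ref{thm:small}]
Put $\Delta=\Delta(A)=D(A)$. This algebra is finitely generated. It embeds in the ring of differential operators on a smooth affine open subset of $X$, so $\GK\Delta\leq2d$.

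Let $I$ be the ideal of $Z$, which we may assume nonempty. Choose $a,b\in I$ generating an ideal of height two. Left multiplication by $a$ is an injective endomorphism of the \emph{right} $\Delta$-module $\Delta$. Since $a$ and $b$ commute, left multiplication by $b$ is an endomorphism of the right module $\Delta/a\Delta$. It is injective by Lemma \ref{lem:depth}. Two applications of \eqref{eq:drop} give
\[
\GK\bigl(\Delta/I\Delta\bigr)\;\leq\;\GK\bigl(\Delta/(a\Delta+b\Delta)\bigr)\;\leq\;2d-2.
\]
Let $w=\dim\cW_Z$. By Corollary \ref{cor:lower}, the words of length at most $k$ in $w$ suitable elements of $\Delta$ span a subspace of $\Delta/I\Delta$ of dimension at least $\binom{k+w}{w}$. Hence $w\leq2d-2$.

Now let $Z$ be the locus where $T_X$ is not free. It has codimension at least two, because $X$ is normal. By Lemma \ref{lem:fibers}, all fibers of $\cW$ over $Z$ have dimension at least $d+1$. So $\dim Z+d+1\leq2d-2$, that is, $\dim Z\leq d-3$.
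\end{proof}

\section{Four Vector Fields on a Threefold}\label{sec:three}

At an isolated singular point, Theorem \ref{thm:small} has a concrete meaning.

\begin{lemma}\label{lem:few}
Let $x$ be an isolated singular point of a normal Nakai variety of dimension $d\geq2$. Then there are $2d-2$ vector fields that vanish at $x$ and span the tangent space at every other point near $x$.
\end{lemma}

\begin{proof}
The cone $\cW_x\subset\CC^m$ has dimension at most $2d-2$. So there are $2d-2$ linear forms in $s$ whose only common zero on $\cW_x$ is the origin. The projectivization of $\cW$ is proper over $X$, so the same holds for $\cW_y$ whenever $y$ is near $x$. For smooth $y$, this says that the corresponding combinations of the $\theta_j$ span $T_yX$. All derivations vanish at an isolated singular point \cite{Sei2}.
\end{proof}

For $d=3$ we show that such vector fields cannot exist on a complete intersection. We adapt the strategy that Scheja and Storch \cite{SS} used for hypersurfaces with free tangent sheaf: a structure theorem lifts the Jacobian matrix to the ambient space, where it drops rank on too large a set. The following lemma provides the contradiction.

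\begin{lemma}\label{lem:rank}
Let $f=(f_1,\ldots,f_c):(\CC^n,0)\to(\CC^c,0)$ be holomorphic, with Jacobian matrix $J$. Let $\tilde J$ be a holomorphic matrix congruent to $J$ modulo $\langle f_1,\ldots,f_c\rangle$. Let $(\Sigma,0)$ be an irreducible germ of dimension $c\geq1$ on which $f$ is finite. Then $\tilde J$ has rank $c$ at a general point of $\Sigma$.
\end{lemma}

\begin{proof}
Take a resolution $\rho:\tilde\Sigma\to\Sigma$ on which $f_1,\ldots,f_c$ generate an invertible ideal. The germ $f|_\Sigma$ is finite and surjective, so $\tilde\Sigma$ maps onto the blow-up of $(\CC^c,0)$. Hence some component $E$ of the divisor $\rho^{-1}(0)$ maps onto $\PP^{c-1}$. Near a general point of $E$ there are coordinates $t,v_2,\ldots,v_c$ and an integer $\mu\geq1$ such that $E=\{t=0\}$ and
\[
f\circ\rho\;=\;t^\mu\,(1,v_2,\ldots,v_c).
\]
Let $M$ be the $n\times c$ matrix with columns $t\,\partial\rho/\partial t$ and $\partial\rho/\partial v_2,\ldots,\partial\rho/\partial v_c$. All its entries are divisible by $t$, because $\rho$ vanishes on $E$.

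By the chain rule, $JM=t^\mu N$, where $N$ is triangular with diagonal $(\mu,1,\ldots,1)$. The entries of $(\tilde J-J)M$ are divisible by $t^{\mu+1}$. So $\tilde JM$ is invertible for small $t\neq0$.
\end{proof}

\begin{proposition}\label{prop:four}
Let $(V,0)$ be a three-dimensional complete intersection germ that is smooth off the origin. Then no four vector fields vanishing at $0$ span the tangent bundle of $V\setminus\{0\}$.
\end{proposition}

\begin{proof}
Suppose that such vector fields exist. If $V$ is smooth, they form a $3\times4$ matrix that vanishes at $0$. Its maximal minors then vanish on a set of codimension at most two, a contradiction.

So let $V$ be singular. Write its local ring as $B=R/\langle f_1,\ldots,f_c\rangle$, where $R=\CC\{x_1,\ldots,x_n\}$, $n=c+3$, $c\geq1$, and each $f_i$ vanishes to order at least two.

\smallskip
\emph{Step 1: a resolution of the Jacobian matrix.} On the punctured spectrum $U$ of $B$, the vector fields give a surjection $\cO_U^4\to T_U$. Its kernel is the line bundle $(\det T_U)^{-1}$, which is trivial for a complete intersection. Since $B$ has depth three, $H^1(U,\cO_U)=0$. Taking sections and using $\Der(B)=\ker J$, we obtain an exact sequence
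\begin{equation}\label{eq:res}
0\longrightarrow B\xrightarrow{\;h\;}B^4\xrightarrow{\;\Theta\;}B^n\xrightarrow{\;J\;}B^c\longrightarrow T^1\longrightarrow0 .
\end{equation}
The module $T^1$ is nonzero of finite length, so it is perfect of grade three. The matrices $\Theta$ and $J$ vanish at $0$. So does $h$, as otherwise $T^1$ would have projective dimension two.

Hence the dual of \eqref{eq:res} is a minimal free resolution of $B/I$, where $I=\langle h_1,h_2,h_3,h_4\rangle$. Its last matrix is the transpose of $J$.

\smallskip
\emph{Step 2: linking to Pfaffians.} After a change of generators, $h_1,h_2,h_3$ is a regular sequence. Let $H$ be the ideal it generates, and put $L=H:I$. This is a proper ideal, since $I$ needs four generators. Duality in the Artinian Gorenstein ring $B/H$ gives $I=H:L$. We also have
\[
L/H\;\simeq\;\Ext^3_B(B/I,B)\;=\;T^1\qquad\text{and}\qquad\Ext^3_B(B/L,B)\;\simeq\;I/H .
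\]
The first isomorphism shows that $L$ is perfect. The module in the second is cyclic. Thus $L$ is a Gorenstein ideal of grade three.

We use the theorem of Buchsbaum and Eisenbud \cite[Theorem 2.1]{BE}. It says that the Gorenstein ideals of grade three in a Noetherian local ring are exactly the ideals of grade three generated by the submaximal Pfaffians of a skew-symmetric matrix of odd size with entries in the maximal ideal.

\smallskip
\emph{Step 3: lifting.} Lift such a matrix for $L$ to a skew-symmetric matrix over $R$, and let $\tilde L\subset R$ be its Pfaffian ideal. Lift $h_1,h_2,h_3$ to elements of $\tilde L$, and let $\tilde H$ be the ideal they generate. Together with $f_1,\ldots,f_c$, these lifts form a system of parameters of $R$. Hence $S=R/\tilde H$ is Gorenstein of dimension $c$, and $f$ is a regular sequence on it.

The ideal $\tilde L$ has grade at least three, so exactly three, as it is Pfaffian. By \cite{BE}, the ring $R/\tilde L$ is a maximal Cohen--Macaulay $S$-module. Put $\tilde I=\tilde H:\tilde L$. Dualizing $0\to\tilde LS\to S\to R/\tilde L\to0$ into $S$ gives
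\[
0\longrightarrow\tilde IS\longrightarrow S\longrightarrow\Hom_S(\tilde LS,S)\longrightarrow0 .
\]
All modules here are maximal Cohen--Macaulay, and for such modules dualizing commutes with reduction modulo $f$. Therefore $R/\tilde I$ is Cohen--Macaulay of dimension $c$, the sequence $f$ is regular on it, and $\tilde IB=H:L=I$.

It follows that a minimal free resolution of $R/\tilde I$ reduces modulo $f$ to a minimal free resolution of $B/I$. Minimal resolutions are unique, and changes of basis lift from $B$ to $R$. So we may assume that the last matrix is the transpose of a matrix $\tilde J$ that is congruent to $J$ modulo $f$.

The cokernel of $\tilde J$ is $\Ext^3_R(R/\tilde I,R)$, whose support is $V(\tilde I)$. Thus $\tilde J$ has rank less than $c$ on all of $V(\tilde I)$. This germ has dimension $c$ and meets $V$ only in the origin, so $f$ is finite on it. This contradicts Lemma \ref{lem:rank}.
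\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Let $(V,0)\to(X,x)$ be the quotient map. It is unramified off $0$, so $V$ is smooth off $0$, and hence normal. Suppose that $X$ is a Nakai variety. The four vector fields of Lemma \ref{lem:few} lift to $V\setminus\{0\}$, where they span the tangent bundle. They extend across $0$ by normality.

The lifts preserve the ideal generated by $\fm_x$. In characteristic zero they then preserve its radical, which is the maximal ideal of $V$ at $0$. So they vanish at $0$. This contradicts Proposition \ref{prop:four}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
A terminal threefold singularity is isolated. It is the quotient of a hypersurface germ, possibly smooth, by a cyclic group acting freely off the origin \cite{Rei}. So Theorem \ref{thm:three} applies.

Now let $X$ be a Nakai variety that is a local complete intersection of dimension at most three. By Lemma \ref{lem:traves} and Serre's criterion, $X$ is normal. By Theorem \ref{thm:small}, the sheaf $T_X$ is locally free in codimension two. A local complete intersection is smooth wherever its tangent sheaf is locally free, by K\"allstr\"om \cite{Kal}. So $X$ is smooth, or it is a threefold with isolated singular points. Theorem \ref{thm:three} excludes the latter.
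\end{proof}

We end with the question that Lemma \ref{lem:few} leaves behind. Which isolated singularities of dimension $d$ carry $2d-2$ vector fields that span the tangent bundle of a punctured neighborhood? For normal surfaces these are the singularities with free tangent sheaf. Proposition \ref{prop:four} shows that no complete intersection of dimension three has this property. Its proof rests on the structure theory of ideals of grade three, and we have no substitute when $d\geq4$. Any class of normal isolated singularities without this property satisfies Nakai's conjecture.

\end{document}
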